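# Simple zeros of degree two L-functions, and zeta gaps below half the mean spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive proportion of the zeros of any cuspidal $\mathrm{GL}_2/\mathbb Q$ $L$-function are simple, assuming the Riemann hypothesis for that function. Unconditionally, the $L$-function of every holomorphic newform has $\gg T^{1/3-\varepsilon}$ simple zeros with ordinates in $(T,2T]$, and $\gg T^{1/2-\varepsilon}$ in level one. Finally, on the Riemann hypothesis, infinitely many gaps between zeros of $\zeta(s)$ are strictly smaller than half the mean spacing. This reaches a threshold singled out by Conrey and Iwaniec.

## 1. Introduction

Conrey and Iwaniec [CI] studied the spacing of zeros of $\zeta(s)$, and of degree two Hecke $L$-functions, in order to bound class numbers. The class number bound has since been obtained by other means [OAI]. This paper treats two basic questions about the zeros themselves that remained open.

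1. In degree two, is a positive proportion of the zeros simple?
2. Do gaps between zeta zeros fall below half the average infinitely often?

Write $N(T)$ for the number of nontrivial zeros with ordinate in $(0,T]$, counted with multiplicity, and $N_s(T)$ for the number of simple ones. In degree $d$ we have $N(T)\sim \frac d{2\pi}T\log T$.

### Previous work on simple zeros

For $\zeta$, Montgomery [Mo] proved on the Riemann hypothesis (RH) that at least two thirds of the zeros are simple. Alpöge and Furman [AF] removed the hypothesis. In degree $d$, Montgomery's method bounds the mean multiplicity by $d+\frac1{3d}$. For $d=2$ this is $13/6$, which does not produce a single simple zero.

For holomorphic newforms the following was known.

* On RH for the $L$-function, Milinovich and Ng [MN] proved $N_s(T)\ge T(\log T)^{-\varepsilon}$. Gonçalves, de Laat and Leijenhorst [GLL] obtained a proportion $0.2997$ of zeros of multiplicity at most two. They call the positive proportion problem for simple zeros "notoriously difficult".
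* Unconditionally, Conrey and Ghosh [CG] proved $N_s(T)=\Omega(T^{1/6-\varepsilon})$ for Ramanujan's $\Delta$. Booker [Bo] found infinitely many simple zeros for every newform. De Faveri [dF] obtained $\Omega(T^{2/27-\varepsilon})$ in general and $\Omega(T^{1/5-\varepsilon})$ in level one. Pearce-Crump [PC] combines de Faveri's argument with the sixth moment at arbitrary level.

These power bounds rest on a lower bound of order $T^{1/2}$ for a sum of $|L'(\rho)|$. With the sixth moment, that input gives at best the exponent $1/5$.

### Results

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Let $\Pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_{\mathbb Q})$, and assume RH for $L(s,\Pi)$. Then for all large $T$,*
$$N_s(T)\ge c\,N(T).$$
*In fact at least $cN(T)$ of these simple zeros are at distance at least $c/\log T$ from every other zero.*

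This covers holomorphic newforms, Maass newforms and elliptic curves over $\mathbb Q$. It also covers the $L$-functions of non-real class group characters in [CI]. The proof works in every degree $d\ge2$ and gives a positive proportion of zeros of multiplicity at most $d-1$; see Theorem 1′.

**Theorem 2.** *Let $f$ be a primitive holomorphic cusp form of any weight, level and nebentypus. Suppose that $p>2$, $\lambda\ge 0$, and that for every $\varepsilon>0$*
$$\int_{-T}^T|L(\tfrac12+it,f)|^p\,dt\ll T^{1+\lambda+\varepsilon}.\tag{1.1}$$
*Then $N_s(2T)-N_s(T)\gg_{f,\varepsilon} T^{1-\frac{2\lambda}{p-2}-\varepsilon}$ for all large $T$. In particular, unconditionally,*
$$N_s(2T)-N_s(T)\gg_{f,\varepsilon}\begin{cases}T^{1/3-\varepsilon}&\text{for every } f,\\ T^{1/2-\varepsilon}&\text{for } f\text{ of level one.}\end{cases}$$

The first case follows by taking $p$ large in the Weyl bound of Booker, Milinovich and Ng [BMN],
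$$L(\tfrac12+it,f)\ll(1+|t|)^{1/3+\varepsilon}.\tag{1.2}$$
The second uses Jutila's bound [Ju], which is (1.1) with $p=6$ and $\lambda=1$. The exponent $1/2$ holds whenever that bound does; see [PC] for the sixth moment at arbitrary level. The Lindelöf hypothesis gives $T^{1-\varepsilon}$.

Now let $\gamma_1\le\gamma_2\le\cdots$ be the positive ordinates of the zeros of $\zeta$, with multiplicity. Conrey and Iwaniec [CI, (1.24)] consider, on RH, the $\theta$ for which $\gamma_{n+1}-\gamma_n<2\pi\theta/\log\gamma_n$ infinitely often. They proposed every $\theta>\frac12$ as a realistic goal, and doubted that the methods of the time could reach $\theta=\frac12$. After Inoue's $0.50895$ [In], Bondarenko and Heap [BH] obtained every $\theta>\frac12$. Durkan and Pearce-Crump [DP] give unconditional and positive proportion versions. We reach $\theta=\frac12$.

**Theorem 3.** *Assume RH. For every $C>0$ there are infinitely many $n$ with*
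$$\gamma_{n+1}-\gamma_n<\frac{\pi}{\log\gamma_n+C}.$$

The results have limits. Theorem 1 needs RH, and its constant is small. Theorem 3 does not give a fixed $\theta<\frac12$, nor the number of small gaps postulated in [CI, (1.22)].

The three proofs are independent. We write $e(x)=e^{2\pi ix}$, and $\tau$ is the divisor function.

## 2. A positive proportion of simple zeros

**Theorem 1′.** *Let $d\ge2$. There is $c_d>0$ with the following property. Let $\Pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_d(\mathbb A_{\mathbb Q})$. Assume RH for $L(s,\Pi)$ and Hypothesis H of [RS]. Then for large $T$, at least $c_dN(T)$ ordinates $\gamma\in(0,T]$ have at most $d-1$ ordinates within distance $c_d/\log T$, counting multiplicity and $\gamma$ itself.*

Hypothesis H is a convergence condition on prime powers. It holds for $d\le3$ [RS, Proposition 2.4], so the case $d=2$ is Theorem 1.

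We replace Montgomery's kernel by one that depends on the surrounding zeros. It is designed to give extra weight to zeros in sparse regions. This is in the spirit of the resonance weights of Montgomery–Odlyzko [MO] and Inoue [In], but our kernel is not a product of a weight and a fixed kernel. Its main term keeps the full bandwidth $1/d$, and the correction at frequency $w$ gives up only $w$ of it.

### 2.1. The Rudnick–Sarnak formula

Put $\theta=1/d$ and $N=N(T)$. Let $x_1,\dots,x_N$ be the numbers $\gamma\, d\log T/2\pi$ for $0<\gamma\le T$, listed with multiplicity. They are real by RH. Give the hyperplane $H_n=\{\xi\in\mathbb R^n:\sum\xi_j=0\}$ Lebesgue measure in any $n-1$ of the coordinates.

The only arithmetic input is the following.

**Theorem (Rudnick–Sarnak [RS, Theorems 3.1 and 3.2]).** *Assume the hypotheses of Theorem 1′. Let $\Phi$ be smooth on $H_n$, with compact support in $\sum|\xi_j|<2\theta$. Put $F(y)=\int_{H_n}\Phi(\xi)e(\xi\cdot y)\,d\xi$. Then*
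$$\lim_{T\to\infty}\frac1N\sum_{i_1,\dots,i_n\le N}F(x_{i_1},\dots,x_{i_n})=\sum_M\int_{\mathbb R^M}\Phi\Big(\sum_{(a,b)\in M}v_{ab}(\mathbf e_a-\mathbf e_b)\Big)\prod_{(a,b)\in M}|v_{ab}|\,dv_{ab}.\tag{2.1}$$
*The indices $i_1,\dots,i_n$ need not be distinct. The sum on the right is over all sets $M$ of disjoint pairs $a<b$ in $\{1,\dots,n\}$, and the empty set contributes $\Phi(0)$.*

**Lemma 1.** *Let $B_i=\sum_{j\le N}(1+|x_i-x_j|)^{-2}$, so that $B_i\ge1$. Then $\sum_iB_i^4\ll_d N$ for large $T$.*

*Proof.* Let $n_\ell$ be the number of $x_i$ in $[\ell,\ell+1)$. Take a Schwartz function $\omega\ge0$ with $\omega\ge1$ on $[-1,1]$ and $\widehat\omega$ compactly supported in $(-\theta/4,\theta/4)$. Applying (2.1) to $\prod_{j=2}^5\omega(y_j-y_1)$ gives $\sum n_\ell^5\ll_d N$.

For $x_i\in[\ell,\ell+1)$, Hölder's inequality gives $B_i^4\ll\sum_r n_{\ell+r}^4(1+|r|)^{-2}$. Sum over $i$ and use $n_\ell n_{\ell+r}^4\le n_\ell^5+n_{\ell+r}^5$. ∎

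### 2.2. The kernel

Let $\Delta=\{(u,w):u>0,\ w>0,\ u+w<\theta\}$. For real $\varphi\in C_c^\infty(0,\theta)$ and real $g\in C_c^\infty(\Delta)$, define
$$\Psi(x,y)=\int\varphi(u)\,e\big(ux+(\theta-u)y\big)\,du-\sum_{k\le N}\iint g(u,w)\,e\big(ux+(\theta-u-w)y+wx_k\big)\,du\,dw.$$
Put
$$Q_1=\sum_{i\le N}|\Psi(x_i,x_i)|^2,\qquad Q_2=\sum_{i,j\le N}|\Psi(x_i,x_j)|^2 .$$

**Lemma 2.** *Let $a=\int\varphi$ and $b(w)=\int g(u,w)\,du$. Then $Q_1/N\to q_1$ and $Q_2/N\to q_2$, where*
$$q_1=a^2-2a\int w\,b(w)\,dw+\int w\,b(w)^2\,dw$$
*and*
$$\begin{aligned}q_2={}&\int\varphi(u)^2du+\iint|u-u'|\varphi(u)\varphi(u')\,du\,du'\\&-2\iint w\,g(u,w)\big(\varphi(u)+\varphi(u+w)\big)\,du\,dw\\&+\iint w\,g(u,w)^2\,du\,dw+\iiint w|u-u'|\,g(u,w)g(u',w)\,du\,du'\,dw\\&+2\iiint ww'\,g(u,w)g(u+w,w')\,du\,dw\,dw'.\end{aligned}$$

*Proof.* Every exponential in $\Psi(x_i,x_j)$ has the form $e(ux_i+vx_j+wx_k)$ with $u,v>0$, $w\ge0$ and $u+v+w=\theta$. Here $w=0$ in the $\varphi$-term. So the frequencies occurring in $|\Psi(x_i,x_j)|^2$ are
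$$\xi=(u-u',\ v-v',\ w,\ -w').$$
They sum to zero, and
$$\sum|\xi_j|<(u+v+w)+(u'+v'+w')=2\theta.$$
Thus (2.1) applies to each term in the expansion of $Q_2$.

*The $\varphi\varphi$ term.* Here $n=2$ and $\Phi=\int\varphi(u)\varphi(u-\xi_1)\,du$. This gives the first line of $q_2$.

*The $g\varphi$ term.* Here $n=3$ and $\Phi=-\int g(u,\xi_3)\varphi(u-\xi_1)\,du$. This vanishes at $\xi_3=0$, so the index 3 must be paired. The pair $(2,3)$ has $\xi_1=0$, and the pair $(1,3)$ has $\xi_1=-\xi_3$. Adding the complex conjugate term gives the second line.

*The $gg$ term.* Here $n=4$ and $\Phi=\int g(u,\xi_3)g(u-\xi_1,-\xi_4)\,du$. Both 3 and 4 must be paired. The sets $\{(3,4)\}$ and $\{(1,2),(3,4)\}$ give the third line. The set $\{(1,3),(2,4)\}$ has $\xi=(-w,w',w,-w')$ and gives half of the last line. The set $\{(1,4),(2,3)\}$ has $\xi=(w',-w,w,-w')$. After replacing $u$ by $u+w'$ and exchanging $w$ with $w'$, it gives the other half.

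For $Q_1$, note that
$$|\Psi(x_i,x_i)|=\Big|a-\sum_k\int b(w)\,e\big(w(x_k-x_i)\big)\,dw\Big|.$$
On squaring, the cross term has frequencies $(-w,w)$, and the last term has frequencies $(w'-w,w,-w')$. Both lie in the permitted range. Since $b(0)=0$, only the pair $(1,2)$ contributes to the cross term, and only $(2,3)$ to the last term. This gives $q_1$. ∎

**Lemma 3.** *There are $\varphi$ and $g$, depending only on $d$, for which $q_2<d\,q_1$.*

*Proof.* First evaluate the expressions of Lemma 2 at
$$\varphi=1\ \text{ on }(0,\theta),\qquad g(u,w)=\kappa\sqrt{\theta/w}\ \text{ on }\Delta .$$
We need the integrals
$$\int_0^1\sqrt x\,(1-x)\,dx=\frac4{15},\qquad \iint_{\substack{x,y>0\\x+y<1}}\sqrt{xy}\,(1-x-y)\,dx\,dy=\frac{\Gamma(3/2)^2}{\Gamma(5)}=\frac\pi{96}.$$
Taking the terms in the order in which they are written,
$$q_1=\theta^2-\frac{8\kappa}{15}\theta^4+\frac{\kappa^2}3\theta^4,$$
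$$q_2=\theta+\frac{\theta^3}3-\frac{16\kappa}{15}\theta^3+\frac{\kappa^2}2\theta^3+\frac{\kappa^2}{12}\theta^5+\frac{\pi\kappa^2}{48}\theta^5 .$$
Choose $\kappa=4/3$. Since $\theta\le\frac12$,
$$d\,q_1-q_2=\theta^3\Big(\frac{11}{135}-\frac{4+\pi}{27}\,\theta^2\Big)\ \ge\ \theta^3\cdot\frac{24-5\pi}{540}\ >\ 0 .$$

Now take nonnegative, smooth, compactly supported functions increasing pointwise to these $\varphi$ and $g$. Each integral in Lemma 2 converges by monotone convergence. So the strict inequality holds for some smooth pair. ∎

For $d=2$, the choice $\kappa=0$ gives Montgomery's ratio $q_2/q_1=13/6$. The choice $\kappa=4/3$ gives $q_2/q_1=1.992\ldots$

### 2.3. Proof of Theorem 1′

Fix $\varphi$ and $g$ as in Lemma 3, and put $\delta=dq_1-q_2>0$. Constants below depend only on $d$. Integrating by parts twice in $w$ shows that
$$|\Psi(x_i,y)|+|\partial_y\Psi(x_i,y)|\ll B_i\qquad(|y-x_i|\le1).\tag{2.2}$$

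For $0<\eta\le1$ let $m_i=\#\{j\le N:|x_j-x_i|\le\eta\}$, and note that $m_i\le4B_i$. Keep only the terms of $Q_2$ with $|x_j-x_i|\le\eta$. By (2.2) and Lemma 1,
$$Q_2\ge\sum_im_i|\Psi(x_i,x_i)|^2-O\Big(\eta\sum_iB_i^3\Big)\ge\sum_im_i|\Psi(x_i,x_i)|^2-O(\eta N).$$

Let $I=\{i:m_i\le d-1\}$. By (2.2), the Cauchy–Schwarz inequality and Lemma 1,
$$(\delta+o(1))N=dQ_1-Q_2\le d\sum_{i\in I}|\Psi(x_i,x_i)|^2+O(\eta N)\le C\sqrt{|I|\,N}+C\eta N .$$
Take $\eta=\min(1,\delta/2C)$. Then $|I|\ge(\delta/3C)^2N$ for large $T$.

A distance $\eta$ between the $x_i$ is a distance $2\pi\eta/(d\log T)$ between ordinates. Only $O_\Pi(\log T)$ ordinates lie that close to an end of $(0,T]$. Discarding them completes the proof. ∎

## 3. Simple zeros unconditionally

Let $f$ have level $q$, and write $L(s)=L(s,f)=\sum a(n)n^{-s}$. By Deligne and Deligne–Serre, the local parameters have modulus at most one, so $|a(n)|\le\tau(n)$. Constants in this section may depend on $f$.

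Following [CG], put
$$D(s)=L(s)\,(\log L)''(s)=\sum_n b(n)n^{-s}.$$
The nonreal poles of $D$ are exactly the nonreal simple zeros of $L$. The coefficients of $(\log L)''$ are supported on prime powers and bounded by $2\Lambda(n)\log n$. Hence
$$|b(n)|\le2\tau(n)\log^2n,\qquad b(pl)=a(p)b(l)+b(p)a(l)\quad(p\text{ prime},\ p\nmid l).\tag{3.1}$$

For $j=0,1$ let $W_j(y)=\frac1{2\pi i}\int_{(1)}y^{-w}w^je^{w^2}dw$. Explicitly,
$$W_0(y)=\frac{e^{-(\log y)^2/4}}{2\sqrt\pi},\qquad W_1(y)=\tfrac12(\log y)\,W_0(y).$$
With $c_t=t\sqrt q/2\pi$, define
$$A(t)=\sum_n\frac{b(n)}{n^{1/2+it}}W_1\Big(\frac n{c_t}\Big),\qquad B(t)=\sum_n\frac{a(n)}{n^{1/2+it}}W_0\Big(\frac n{c_t}\Big).$$

We show that $\operatorname{Re}(A\overline B)$ is negligible away from simple zeros, although its mean value has order $\log T$.

### 3.1. Away from simple zeros

**Lemma 4.** *Let $t\in[T,2T]$, and suppose no simple zero has ordinate within $2\log T$ of $t$. Then $\operatorname{Re}\big(A(t)\overline{B(t)}\big)\ll T^{-1/3+\varepsilon}$.*

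*Proof.* Let $\frac12\le\operatorname{Re}s\le\frac32$ and $|\operatorname{Im}s-t|\le\log T$. There are $O(\log T)$ zeros within distance 1 of $s$. So some circle about $s$, of radius between $\varepsilon$ and $2\varepsilon$, stays at distance $\gg_\varepsilon1/\log T$ from all zeros.

On this circle, $(\log L)''\ll\log^3T$ by the Hadamard product. Also $L\ll T^{1/3+O(\varepsilon)}$ there, by (1.2), the functional equation and convexity. As $D$ has no pole inside the circle, the maximum principle gives $D(s)\ll T^{1/3+\varepsilon}$, after renaming $\varepsilon$.

We may therefore move the part $|\operatorname{Im}w|\le\log T$ of each Mellin integral to $\operatorname{Re}w=0$:
$$A(t)=\frac1{2\pi}\int_{|v|\le\log T}D(\tfrac12+it+iv)\,c_t^{iv}\,iv\,e^{-v^2}dv+O(T^{-1}),$$
$$B(t)=\frac1{2\pi}\int_{|v|\le\log T}L(\tfrac12+it+iv)\,c_t^{iv}\,e^{-v^2}dv+O(T^{-1}).$$

The functional equation and Stirling's formula give a smooth real function $\vartheta$ such that $Z(u)=e^{i\vartheta(u)}L(\frac12+iu)$ is real, $\vartheta'(u)=\log c_u+O(1/u)$, and $\vartheta''(u)\ll1/u$. Then
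$$e^{i\vartheta(u)}D(\tfrac12+iu)=-Z(u)\,(Z'/Z)'(u)+i\vartheta''(u)Z(u),$$
whose imaginary part is $O(T^{-2/3+\varepsilon})$. For $|v|\le\log T$ we also have
$$e^{i\vartheta(t)}c_t^{iv}=e^{i\vartheta(t+v)}\big(1+O(T^{-1}\log^2T)\big).$$
Thus $\operatorname{Re}(e^{i\vartheta(t)}A(t))$ and $\operatorname{Im}(e^{i\vartheta(t)}B(t))$ are both $O(T^{-2/3+\varepsilon})$. Since $A(t),B(t)\ll T^{1/3+\varepsilon}$, the lemma follows. ∎

### 3.2. A shifted convolution sum

We use two published estimates.

**Holowinsky [Ho].** *Uniformly for multiplicative $\lambda_1,\lambda_2$ with $|\lambda_i|\le\tau$, and for $0<|h|\le X$,*
$$\sum_{m\le X}|\lambda_1(m)\lambda_2(m+h)|\ll_\varepsilon\frac{\tau(|h|)\,X}{(\log X)^{2-\varepsilon}}\prod_{p\le X}\Big(1+\frac{|\lambda_1(p)|}p\Big)\Big(1+\frac{|\lambda_2(p)|}p\Big).\tag{3.2}$$

**Harcos [Ha, Theorem 1].** *Let $F$ be smooth and supported on $x,y\asymp Y$, with $x^iy^j\partial_x^i\partial_y^jF\ll_{i,j}1$. For coprime positive integers $l_1,l_2$ and $r\ne0$,*
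$$\sum_{l_1n_1-l_2n_2=r}\overline{a(n_1)}\,a(n_2)\,F(l_1n_1,l_2n_2)\ll Y^{9/10+\varepsilon}.\tag{3.3}$$

We also need the bound of Elliott, Moreno and Shahidi [EMS],
$$\prod_{p\le X}\Big(1+\frac{|a(p)|}p\Big)\ll(\log X)^{17/18}.\tag{3.4}$$
Their argument applies to any $f$. For $p\nmid q$, the number $y_p=|a(p)|^2-1$ is the coefficient of the adjoint lift $\operatorname{Ad}f$ [GJ]. Rankin–Selberg theory gives $\sum_{p\le X}y_p/p=O(1)$ and $\sum_{p\le X}y_p^2/p\ge\log\log X-O(1)$. Since $|a(p)|\le2$, we have $|a(p)|\le1+y_p/2-y_p^2/18$, and (3.4) follows.

**Lemma 5.** *Let $V$ be smooth and supported in $[1,2]$, with $V^{(j)}\ll_j1$. For $0<|h|\le X^{1/2}$,*
$$\sum_mb(m)\,\overline{a(m+h)}\,V(m/X)\ll\tau(|h|)\,X(\log X)^{19/20}.$$

*Proof.* Let $\mathcal P$ be the set of primes in $[y,X^{1/40}]$, where $y=(\log X)^K$ and $K$ is a large constant. Exponents written $O(1)$ below do not depend on $K$.

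*Integers with no prime factor in $\mathcal P$.* Apply (3.2) with $\lambda_2=a$, and with $\lambda_1$ the restriction of $\tau$ to these integers. The product belonging to $\lambda_1$ is $\ll_K(\log\log X)^2$. By (3.1) and (3.4), their contribution is $\ll\tau(|h|)X(\log X)^{17/18+\varepsilon}$, which is acceptable.

*The other integers.* Let $\omega(l)$ be the number of primes of $\mathcal P$ dividing $l$. Suppose $m$ has a prime factor in $\mathcal P$ but is not divisible by the square of one. Then (3.1) gives the Ramaré identity
$$b(m)=\sum_{\substack{pl=m\\p\in\mathcal P}}\frac{a(p)b(l)+b(p)a(l)}{1+\omega(l)}.$$
For every $m\le2X$, both sides are $O(\tau(m)^2\log^2X)$. Only $O(X/y)$ such $m$ are divisible by the square of a prime of $\mathcal P$. By Cauchy–Schwarz, using the identity for them too costs $Xy^{-1/2}(\log X)^{O(1)}$.

Up to a factor $O(\log^2X)$, we are left with $O(\log X)$ sums
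$$\Sigma=\sum_l\beta_l\sum_{P\le p<2P}\alpha_p\,\overline{a(pl+h)}\,V(pl/X),$$
where $|\alpha_p|\le1$, $|\beta_l|\le\tau(l)$ and $y\le P\le X^{1/40}$. Bilinear sums of this kind were treated by Pitt [Pi]. Cauchy–Schwarz in $l$ gives
$$|\Sigma|^2\ll\frac{X\log^3X}{P}\sum_{p_1,p_2}\Big|\sum_l\overline{a(p_1l+h)}\,a(p_2l+h)\,V\Big(\frac{p_1l}X\Big)\overline{V\Big(\frac{p_2l}X\Big)}\Big|.$$

The terms with $p_1=p_2$ contribute $\ll X(\log X)^{O(1)}$ to the double sum.

If $p_1\ne p_2$, the pairs $(n_1,n_2)=(p_1l+h,\,p_2l+h)$ are exactly the integer solutions of
$$p_2n_1-p_1n_2=(p_2-p_1)h,$$
and the right side is nonzero. So (3.3) applies with $Y=PX$ and
$$F(x,x')=V\Big(\frac{x/p_2-h}X\Big)\overline{V\Big(\frac{x'/p_1-h}X\Big)}.$$
Altogether,
$$|\Sigma|^2\ll X^2y^{-1}(\log X)^{O(1)}+(PX)^{19/10+\varepsilon}.$$
Since $\frac{41}{40}\cdot\frac{19}{10}<2$, taking $K$ large completes the proof. ∎

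### 3.3. The mean value

Fix a smooth $\Phi\ge0$ supported in $[\frac54,\frac74]$, with integral 1.

**Lemma 6.** *There is $\kappa_f>0$ such that*
$$\int\Phi(t/T)A(t)\overline{B(t)}\,dt=\kappa_f\,T\log T+O\big(T(\log T)^{19/20}\big).$$

*Proof.* Expand $A\overline B$ as a sum of terms $b(m)\overline{a(n)}$.

*The diagonal $m=n$.* Let $S(s)=\sum b(n)\overline{a(n)}n^{-s}$. Let $R(s)$ be $\zeta(s)L(s,\operatorname{Ad}f)$ without its Euler factors at $p\mid q$. Define multiplicative coefficients $b_\alpha$ by
$$\sum b_\alpha(n)n^{-s}=\frac{L(s+\alpha)L(s-\alpha)}{L(s)}.$$
Then $b(n)=\frac12\partial_\alpha^2b_\alpha(n)|_{\alpha=0}$. Comparing Euler factors gives
$$\sum b_\alpha(n)\overline{a(n)}n^{-s}=E(s,\alpha)\frac{R(s+\alpha)R(s-\alpha)}{R(s)},$$
where $E$ is holomorphic and bounded for $\operatorname{Re}s\ge\frac34$ and $|\alpha|\le\frac1{10}$. Therefore
$$S(s)=E(s,0)R(s)(\log R)''(s)+\tfrac12E_{\alpha\alpha}(s,0)R(s).$$

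The function $E(s,0)R(s)=\sum|a(n)|^2n^{-s}$ has a simple pole at $s=1$ with residue $r>0$. So $S(s)\sim r(s-1)^{-3}$ as $s\to1$. By the standard zero-free region for $R$ [IK, Chapter 5], $S$ is otherwise holomorphic, with polynomial growth, on $\operatorname{Re}s\ge1$.

The Mellin transform of $W_0W_1$ is $\kappa_0we^{w^2/2}$, where $\kappa_0=1/(4\sqrt{2\pi})$. Move the contour to $\operatorname{Re}w=0$, indented to the left at the origin. This gives
$$\sum_n\frac{b(n)\overline{a(n)}}n(W_0W_1)\Big(\frac n{c_t}\Big)=\frac{\kappa_0}{2\pi i}\int_{(1)}S(1+w)\,c_t^w\,we^{w^2/2}dw=\kappa_0r\log c_t+O(1).$$
So the diagonal contributes $\kappa_0r\,T\log T+O(T)$.

*The terms $n=m+h$ with $h\ne0$.* The weight of $b(m)\overline{a(m+h)}$ is
$$K_h(m)=\frac1{\sqrt{m(m+h)}}\int\Phi\Big(\frac tT\Big)\Big(1+\frac hm\Big)^{it}W_1\Big(\frac m{c_t}\Big)W_0\Big(\frac{m+h}{c_t}\Big)dt .$$
Split the sum over $m$ smoothly into dyadic ranges $[X,2X]$. By the rapid decay of $W_0$ and $W_1$ at $0$ and $\infty$, the ranges with $X\notin[T^{9/10},T^{11/10}]$ contribute $O(1)$. Repeated integration by parts in $t$ shows that the terms with $|h|>T^{1/5}$ also contribute $O(1)$.

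For the remaining terms, the same two facts give, for all $j$ and $J$,
$$m^jK_h^{(j)}(m)\ll_{j,J}\Big(\frac XT+\frac TX\Big)^{-2J}\Big(1+\frac{T|h|}X\Big)^{-J}\le\Big(\frac XT+\frac TX\Big)^{-J}|h|^{-J}.$$
Apply Lemma 5 and sum over $h$ and $X$. The total is $O(T(\log T)^{19/20})$. ∎

### 3.4. Proof of Theorem 2

Let $\mathcal E$ be the set of $t\in[\frac54T,\frac74T]$ within $2\log T$ of the ordinate of a simple zero. Its measure satisfies
$$|\mathcal E|\le4\log T\,\big(N_s(2T)-N_s(T)\big).$$
Lemmas 4 and 6 give $\int_{\mathcal E}|AB|\,dt\gg T\log T$.

Truncate $A$ at $n\le T^{1+\varepsilon}$, and write $W_1$ as its Mellin integral on $\operatorname{Re}w=0$. The mean value theorem for Dirichlet polynomials then gives $\int_T^{2T}|A|^2\ll T^{1+\varepsilon}$.

Since $L$ is entire, $|B(t)|\le\int|L(\frac12+it+iv)|e^{-v^2}dv$. So (1.1) gives $\int_T^{2T}|B|^p\ll T^{1+\lambda+\varepsilon}$.

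By Hölder's inequality,
$$T\ll T^{\frac12+\frac{1+\lambda}p+\varepsilon}\,|\mathcal E|^{\frac12-\frac1p}.$$
Hence $|\mathcal E|\gg T^{1-2\lambda/(p-2)-\varepsilon}$, after renaming $\varepsilon$. ∎

## 4. Gaps below half the mean spacing

We use the idea of Bondarenko and Heap [BH] of testing a quotient of shifted zeta functions against a Möbius polynomial. The new step is to take the polynomial longer than $T$. This creates off-diagonal terms, which we remove by averaging over $T$. For that we need Tao's theorem [Ta]: for each fixed $h\ne0$,
$$\sum_{n\le Y}\frac{\mu(n)\mu(n+h)}n=o(\log Y).\tag{4.1}$$

Assume RH, and suppose for contradiction that $\gamma_{n+1}-\gamma_n\ge\pi/(\log\gamma_n+C)$ for all large $n$. Fix a large $H$. For large real $T$ put
$$\delta=\frac\pi{\log T+C+2},\qquad X=HT .$$
Errors written $o(1)$ may depend on all fixed parameters.

**Step 1: positivity.** Let $Z(z)=e^{i\vartheta(z)}\zeta(\frac12+iz)$ now be Hardy's function. Each ordinate $\gamma\in[T,2T]$ is a simple zero of $Z$, and $Z$ has no zero in $(\gamma,\gamma+\delta]$. So $Z(\gamma+\delta)/Z'(\gamma)>0$. Put
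$$F(z)=\frac{Z(z+\delta)}{Z(z)}\sum_{m\le X}\frac{\mu(m)}{m^{1/2+i(z+\delta)}}\sum_{n\le X}\frac{\mu(n)}{n^{1/2-i(z+\delta)}}.$$
This function is real on the real axis, and its residues at these $\gamma$ are nonnegative.

Let $\Phi(u)$ be the multiple of $(u-1)^{10}(2-u)^{10}$ with $\int_1^2\Phi=1$. By [Ti, Theorem 14.16], we can choose $T_1\in[T,T+1]$ and $T_2\in[2T-1,2T]$ so that $1/\zeta(\sigma+iT_j)\ll T$ for $\frac12\le\sigma\le2$.

Integrate $F(z)\Phi(z/T)$ around the rectangle with vertices $T_j\pm\frac35i$. On the vertical sides, $F\ll_HT^4$ and $\Phi(z/T)\ll T^{-10}$. On the two horizontal sides the integrands are complex conjugates. The residue theorem therefore gives
$$\operatorname{Im}\int_T^{2T}F(t-\tfrac35i)\,\Phi\Big(\frac{t-\frac35i}T\Big)dt\ge-o(1).\tag{4.2}$$

**Step 2: expansion.** The line in (4.2) corresponds to $\operatorname{Re}s=\sigma=\frac{11}{10}$. On it,
$$\frac{\zeta(s+i\delta)}{\zeta(s)}\sum_{m\le X}\frac{\mu(m)}{m^{s+i\delta}}=\sum_{m\ge1}\frac{r(m)}{m^s},$$
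where $|r(m)|\le\tau(m)^2$ for all $m$, and $r(m)=\mu(m)$ for $m\le X$.

By Stirling's formula, for $z=t-\frac35i$,
$$e^{i\vartheta(z+\delta)-i\vartheta(z)}\Phi(z/T)=(t/2\pi)^{i\delta/2}\Phi(t/T)+O(1/T).$$
The mean value theorem shows that the sum over $n$ in $F$ has mean size $O_H(T^{3/5})$ on this line. So the error $O(1/T)$ contributes $O_H(T^{3/5})$ to (4.2).

Dividing by $T$, we obtain $\operatorname{Im}J\ge-o(1)$, where
$$J=\Big(\frac T{2\pi}\Big)^{i\delta/2}\sum_{m\ge1}\sum_{n\le X}\frac{r(m)\mu(n)}{n^{1-i\delta}}\Big(\frac nm\Big)^\sigma K_\delta\Big(T\log\frac nm\Big)$$
and
$$K_\delta(v)=\int_1^2\Phi(u)\,u^{i\delta/2}e^{iuv}du\ll(1+|v|)^{-10}.$$
The terms with $n/m\notin[\frac12,2]$ contribute $o(1)$. The remaining terms with $m>X$ contribute $O_H(T^{-1/2})$, because for them $T|\log(n/m)|\ge(m-n)/2H$. We may therefore restrict to $m\le X$, where $r(m)=\mu(m)$.

**Step 3: the diagonal.** Partial summation gives
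$$\sum_{n\le X}\frac{\mu(n)^2}{n^{1-i\delta}}=\frac6{\pi^2}\cdot\frac{X^{i\delta}-1}{i\delta}+O(1),$$
with an absolute implied constant. Also
$$(T/2\pi)^{i\delta/2}K_\delta(0)=i+O_C(\delta),\qquad \delta\log X=\pi+\delta(\log H-C-2).$$
So the diagonal contributes to $\operatorname{Im}J$ the amount
$$\frac6{\pi^2}\cdot\frac{\sin(\delta\log X)}\delta+O_C(1)=-\frac6{\pi^2}\log H+O_C(1)+o(1).$$
The term $O_C(1)$ is bounded independently of $H$.

**Step 4: the off-diagonal.** A remaining term with $m=n+h$ and $h\ne0$ is $\ll n^{-1}\big(n/(T|h|)\big)^{10}$. Fix $0<\eta<1$. The terms with $n\le\eta T$ or $|h|>1/\eta$ then contribute $O_H(\eta^9)$.

For the other terms we have, uniformly as $T\to\infty$,
$$(T/2\pi)^{i\delta/2}n^{i\delta}\to-i,\qquad (n/m)^\sigma K_\delta\big(T\log(n/m)\big)=K_0(-hT/n)+o(1).$$
Define
$$S_h(T)=\sum_{\eta T<n\le HT}\frac{\mu(n)\mu(n+h)}nK_0(-hT/n).$$
The inequality $\operatorname{Im}J\ge-o(1)$ becomes
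$$\frac6{\pi^2}\log H\le O_C(1)+O_H(\eta^9)-\sum_{0<|h|\le1/\eta}\operatorname{Re}S_h(T)+o(1).\tag{4.3}$$

This holds for every large real $T$, so we may average it. Interchanging sum and integral,
$$\int_Y^{Y^2}S_h(T)\frac{dT}T=\Big(\int_\eta^HK_0(-h/x)\frac{dx}x\Big)\sum_{Y<n\le Y^2}\frac{\mu(n)\mu(n+h)}n+O_{\eta,H}(1).$$
By (4.1), this is $o(\log Y)$.

Average (4.3) over $[Y,Y^2]$ against $dT/(T\log Y)$. Let $Y\to\infty$, and then let $\eta\to0$. We obtain $\log H\le O_C(1)$, which is false for large $H$. This proves Theorem 3. ∎
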